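\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\def\dib{\bar\partial}
\def\C{\mathbb C}
\def\R{\mathbb R}
\def\phi{\varphi}
\def\eps{\varepsilon}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Pro}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Exa}[Thm]{Example}
\begin{document}

\begin{abstract}
We prove that a compact, connected, smooth CR submanifold of $\C^n$ of hypersurface type and of dimension at least $3$ is orientable and is the smooth boundary of a complex manifold, whatever its Levi form. In class $C^1$, the solution of the complex Plateau problem has only finitely many singular points, boundary included, apart from crossings. In dimension $3$ it follows that $\dib_b$ has closed range exactly when the manifold is pseudoconvex.
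\end{abstract}

\title[Boundary regularity in the complex Plateau problem]{Boundary regularity in the complex Plateau problem without pseudoconvexity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

A compact, connected, oriented $C^1$ submanifold $M\subset\C^n$ of hypersurface type and of dimension $2p-1\geq3$ bounds, in the sense of currents, a $p$-dimensional complex variety $V$. This is the solution of the complex Plateau problem by Harvey and Lawson \cite{HL75}. It leaves open how $V$ behaves at $M$. An interior branch of $V$ may pass through $M$ even in the strongly pseudoconvex case (\cite{HL75} Example 9.1, \cite{LY98}). Such crossings disappear under normalization, so the real question is whether the normalization of $V$ is a manifold with boundary.

Answers of two kinds are available. With no condition on the Levi form, regularity holds outside a compact subset of $M$ of $(2p-1)$-dimensional measure zero \cite{HL75}. This does not exclude that singularities, or infinite topology, accumulate at $M$. Regularity at all points is known for strongly pseudoconvex $M$ \cite{HL00}, and for smooth pseudoconvex-oriented $M$ by Baracco \cite{B12}. From this and \cite{K86} he deduced that $\dib_b$ has closed range, as Kohn and Nicoara had conjectured \cite{KN06}; see also the survey \cite{BS17}. In the sequel \cite{B12b} a complex strip is attached to every smooth $M$, but regularity of $V$ is again obtained only under pseudoconvexity. The obstacle is that the strip may lie on the wrong side of $M$. Then $V$ is what remains of an analytic set $W$ after the strip is removed, and $W$ may be singular.

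We settle the question with no hypothesis on the Levi form or on orientability. If $M$ is $C^\infty$, it is orientable, and the normalization of $V$ is smooth up to every boundary point and has finitely many singularities. Hence $M$ is the smooth boundary of a compact complex manifold (Theorem~\ref{t3.3}). If $M$ is only $C^k$ with $k\geq1$, the exceptional set is finite once crossings are disregarded (Theorem~\ref{t3.1}), and for each finite $k$ it can be non-empty (Example~\ref{e3.4}). As an application, pseudoconvexity is necessary as well as sufficient for closed range of $\dib_b$ in dimension $3$ (Theorem~\ref{t4.1}). In higher dimension we obtain only a necessary condition for closed range.

The reasons are geometric. The points at which $M$ has a complexification on neither side satisfy a maximum principle, so there are none. The one-sided pieces can then be completed to a variety by counting branches modulo $2$, which requires no orientation. The points at which this variety has a singular branch form an analytic subset of the whole of $\C^n$, across $M$; being compact, it is finite. Finally, an irreducible germ which contains a $C^\infty$ strip is formally smooth, and therefore smooth.

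Several tools are borrowed. Vertical continuation from a graph follows Chirka \cite{C01}, and the calculus of local maximum sets is S\l odkowski's \cite{S81}. Continuation of analytic sets through shrinking spheres is Rothstein's method \cite{R55}, applied to the Plateau problem in \cite{RS66} and \cite{B12b}. The boundary is attached to the normalization as in \cite{HL00}. The analogue of Theorem~\ref{t4.1} for $\dib$ on domains of $\C^2$ is due to Laurent-Thi\'ebaut and Shaw \cite{LS13}.

\section{One-sided complexification}

Throughout, $M$ is a compact, connected submanifold of $\C^n$ without boundary, of class $C^k$ with $1\leq k\leq\infty$, and of dimension $2p-1\geq3$. It is of hypersurface type, that is, $TM\cap JTM$ has complex rank $p-1$.

A \emph{chart} at $x\in M$ is a system of complex affine coordinates $(\zeta,\eta)\in\C^p\times\C^{n-p}$ centered at $x$, with $\zeta=(z',w)$ and $w=u+iv$, in which $T_xM=\{v=0,\ \eta=0\}$. Near $x$, $M$ is the graph $\eta=g(\zeta)$ of a $C^k$ CR map over a $C^k$ hypersurface $\Sigma=\{v=\phi(z',u)\}$. We work in a small cylinder $Q=Q'\times(-b,b)$, where $Q'$ is a ball in the variables $(z',u)$ on which $|\phi|<b/2$ and $|\nabla\phi|\leq1$. We put
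$$
D^\pm=\{\zeta\in Q:\ \pm(v-\phi)>0\},\qquad e=(0,\dots,0,i).
$$
Let $S$ be the sector $\{s\in\C:\Re s\geq-|\Im s|\}$. For $s\in S$ and $\delta\geq0$ we have
\begin{equation}\label{2.1}
s+\delta\in S,\qquad |s+\delta|\geq\tfrac12|s|,\qquad \Re\sqrt s\geq\tfrac13|s|^{1/2}.
\end{equation}
The following facts are classical.

\begin{Pro}[cf.\ \cite{AH72}, \cite{C75}, \cite{HL75}]\label{p2.1}
\

\begin{enumerate}
\item[(i)] A $C^1$ CR function on $\Sigma$ is a jump $F^+-F^-$, where $F^\pm$ are holomorphic on $D^\pm$ and continuous up to $\Sigma$. If $k=\infty$, a CR distribution is the jump of two holomorphic functions of temperate growth, the traces being distributions.
\item[(ii)] Holomorphic functions on the two sides with the same trace near a point of $\Sigma$ are restrictions of one holomorphic function near that point.
\item[(iii)] If $G$ is holomorphic on one side and continuous up to $\Sigma$, and its trace is $C^k$, then $G$ is $C^k$ up to $\Sigma$.
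\end{enumerate}
\end{Pro}

\begin{proof}
We quote the assertions on distributions. For continuous traces, (ii) is Morera's theorem. We recall the remaining arguments, since $\Sigma$ may be only $C^1$.

For (i), extend the function $f$ independently of $v$. The form $\chi_{D^+}\dib f$ is locally bounded, and it is $\dib$-closed by Stokes' theorem and the CR condition. Solve $\dib U=-\chi_{D^+}\dib f$ on the convex set $Q$. By elliptic regularity $U$ is continuous. Take $F^+=f+U$ and $F^-=U$.

For (iii), let the side be $D^+$. The trace $f$ is CR, so $df=\sum a_j\,d\zeta_j$ on $T\Sigma$ for unique $a_j\in C^{k-1}(\Sigma)$. By induction it suffices to show that $\partial G/\partial\zeta_j$ tends to $a_j(y)$ at each $y\in\Sigma$. After subtracting a linear function we have $a(y)=0$, so, given $\eps>0$, $f$ is $\eps$-Lipschitz near $y$. Take $(z',w_0)\in\Sigma$ close to $y$. For $(z',w)\in\overline{D^+}$ the number $s=-i(w-w_0)$ lies in $S$. On the part of this slice where $|s|\leq r$, with $r$ small and fixed, consider
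$$
\frac{G(z',w)-f(z',w_0)}{s+\delta}\,e^{-\Lambda\sqrt{s+\delta}},\qquad \delta>0.
$$
By \eqref{2.1} its modulus is at most $2\eps$ on the boundary, if $\Lambda$ is large independently of $\delta$ and $(z',w_0)$. The maximum principle gives $|G(z',w)-f(z',w_0)|\leq3\eps|s|$ for uniformly small $|s|$. So if $\zeta$ is close to $y$ and at height $d$ above $\Sigma$, the oscillation of $G$ on the ball of center $\zeta$ and radius $d/2$ is $O(\eps d)$. Cauchy's inequality gives $|\partial G(\zeta)|=O(\eps)$.
\end{proof}

A \emph{sheet} at $x\in M$ is a germ of a $C^k$ submanifold with boundary $Y\subset\C^n$ whose boundary is $M$ and whose interior is a complex manifold of dimension $p$. Its tangent space at $y\in M$ is $T_yM+JT_yM$. Thus in any chart it is the graph of a holomorphic extension of $g$ to one side of $\Sigma$. By Proposition~\ref{p2.1} there is at most one sheet on each side, and the union of two opposite sheets is a complex manifold. When $k=\infty$, a CR distribution \emph{extends to $Y$} if it is the trace of a holomorphic function of temperate growth on the interior of $Y$.

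\begin{Thm}\label{t2.2}
$M$ has a sheet at every point. If $k=\infty$ and $f$ is a CR distribution on $M$, then at every point there is a sheet to which $f$ extends.
\end{Thm}

\begin{Rem}
The side may change from point to point. For smooth $M$ the first assertion is \cite{B12b} Theorem 1.1(i), which rests on the extension theorems of \cite{Tr86}, \cite{T88} and on propagation along CR orbits. The proof below uses neither and works in class $C^1$.
\end{Rem}

A relatively closed subset $K$ of an open set $O\subset\C^m$ is a \emph{local maximum set} if it has no \emph{peak}. By a peak we mean a point $y\in K$ together with a function $h$, holomorphic near $y$, such that $h(y)=0$ and $\Re h\leq-c|\zeta-y|^2$ on $K$ near $y$, for some $c>0$. A local maximum set satisfies
\begin{equation}\label{2.2}
\max_{K\cap N}\psi=\max_{K\cap\partial N}\psi
\end{equation}
for $N\subset O$ compact and $\psi$ plurisubharmonic near $K\cap N$, with $\max\emptyset=-\infty$. Indeed, if \eqref{2.2} fails, regularize $\psi$ and add $\eps|\zeta|^2$. The resulting smooth strictly plurisubharmonic function has a local maximum on $K$, and its Levi polynomial there gives a peak.

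\begin{proof}[Proof of Theorem~\ref{t2.2}]
Let $A\subset M$ be the closed set at which the conclusion fails, and suppose $A\neq\emptyset$. Let $x$ be a point of $A$ farthest from the origin of $\C^n$. The affine function $h(\xi)=\langle\xi-x,x\rangle$ satisfies $\Re h\leq-\frac12|\xi-x|^2$ on $A$.

In a chart at $x$, write $g$, respectively $(g,f)$, as a jump $\Phi^+-\Phi^-$. By Proposition~\ref{p2.1}, it extends to $D^\pm$ near $y\in\Sigma$ if and only if $\Phi^\mp$ extends holomorphically across $y$. So $A$ is the set of points across which neither $\Phi^+$ nor $\Phi^-$ extends. By Lemma~\ref{l2.4} below, $A$ is a local maximum set near $\zeta=0$.

Write also $h|_M=H^+-H^-$, and let $N$ be a small closed ball centered at $0$. The functions $H^+(\zeta+\eps e)-H^-(\zeta-\eps e)$ are holomorphic near $\Sigma\cap N$ and converge to $h$ uniformly on $\Sigma\cap N$. Hence \eqref{2.2} holds for $K=A$ and $\psi=\Re h$. This is impossible, because $\Re h$ vanishes at $0$ and is negative on $A\cap\partial N$.
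\end{proof}

\begin{Lem}\label{l2.4}
Let $\Phi^\pm$ be holomorphic maps on $D^\pm$, and let $A$ be the set of points of $\Sigma$ across which neither of them extends holomorphically. Then $A\cap B$ is a local maximum set in a ball $B$ centered at $0$.
\end{Lem}

\begin{proof}
(a) Let $G^+$ be the set of points of $Q$ to which $\Phi^+$ continues analytically along the vertical segment coming down from $D^+$. It is open, contains $D^+$, and is stable under upward translation within $Q$. The continuation is holomorphic and single-valued on $G^+$. Define $G^-$ symmetrically. Then $A=Q\setminus(G^+\cup G^-)$.

Choose $B$ and $t_0>0$ so that $B+te\subset Q$ for $|t|\leq t_0$ and $B\pm t_0e\subset D^\pm$. We claim that $G^\pm\cap B$ are pseudoconvex. Let $H\subset P\subset B$ be a biholomorphic image of a Hartogs figure and its polydisc, with $H\subset G^+$. For $0\leq t\leq t_0$ we have $H+te\subset G^+$, so $\Phi^+$ extends from $H+te$ to a holomorphic map $\Phi_t$ on $P+te$. Moreover $\Phi_{t_0}=\Phi^+$. Fix $\zeta\in P$ and a connected open set $P'\Subset P$ which contains $\zeta$ and meets $H$. For $t'$ close to $t$, the maps $\Phi_t$ and $\Phi_{t'}$ agree on an open subset of $P'+te$, hence on all of it. So the germs of $\Phi_t$ at $\zeta+te$ continue $\Phi^+$ down to $\zeta$. Thus $P\subset G^+$, which proves the claim for $G^+$. The same argument applies to $G^-$.

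\smallskip
(b) Suppose that $(y_0,h)$ is a peak of $A\cap B$. Let $\Pi$ be the complex $2$-plane through $y_0$ parallel to the $z_1$ and $w$ axes; here we use $p\geq2$. Denote its coordinates by $(z,w)$ and put $K^\pm=(B\cap\Pi)\setminus G^\pm$. Then
$$
K^+\subset\{v\leq\phi\},\qquad K^-\subset\{v\geq\phi\},\qquad K^+\cap K^-=A\cap B\cap\Pi.
$$

The sets $K^\pm$ are local maximum sets in $B\cap\Pi$. Indeed, let $(y,q)$ be a peak of $K^+$, valid on a closed ball $N$ centered at $y$. We may take $q$ non-constant, since otherwise $y$ is isolated and any $q$ vanishing at $y$ will do. For $t>0$ the curves $\{q=t\}\cap N$ lie in the pseudoconvex set $G=G^+\cap B\cap\Pi$. Their boundaries lie in the compact subset $\{\Re q\geq0\}\cap\partial N$ of $G$. By the maximum principle for $-\log\operatorname{dist}(\cdot,\partial G)$, these curves stay at a fixed distance from $y$. This contradicts the openness of $q$.

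\smallskip
(c) The fiber product
$$
K=\{(z,w_1,w_2):\ (z,w_1)\in K^+,\ (z,w_2)\in K^-\}
$$
is a local maximum set as well. Otherwise, after a translation, we have $0\in K$ and a holomorphic function $q$ with $q(0)=0$ and
$$
\Re q\leq-c(|z|^2+|w_1|^2+|w_2|^2)\quad\text{on }K\cap\{|z|,|w_1|,|w_2|\leq r\}.
$$
Define the upper semicontinuous function
$$
\mu(z,w_2)=\max\Big(-\tfrac12cr^2,\ \max\{\Re q(z,w_1,w_2):\ (z,w_1)\in K^+,\ |w_1|\leq r\}\Big).
$$
By compactness there is a bidisc $U$ centered at $0$ such that $\Re q<-\frac12cr^2$ whenever $(z,w_2)\in U$, $(z,w_1)\in K^+$ and $|w_1|=r$.

We check that $\mu$ is plurisubharmonic on $U$. On a line $z=\text{const}$ it is a supremum of harmonic functions. On any other line $w_2=\ell(z)$, take a closed disc $\bar\Delta$ and a polynomial $R$ with $\mu\leq\Re R$ on $\partial\Delta$. Then $\Re R\geq-\frac12cr^2$ on $\bar\Delta$. Hence $\Re(q(z,w_1,\ell(z))-R(z))\leq0$ on $K^+\cap\partial N$, where $N=\bar\Delta\times\{|w_1|\leq r\}$. By \eqref{2.2} the same inequality holds on $K^+\cap N$, so $\mu\leq\Re R$ on $\bar\Delta$.

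Now $\mu(0)=0$, while $\mu<0$ at all other points of $K^-\cap U$. This contradicts \eqref{2.2} for $K^-$.

\smallskip
(d) On $K$ put $s=-i(w_2-w_1)$. Since
$$
v_2-v_1\geq\phi(z,u_2)-\phi(z,u_1)\geq-|u_2-u_1|,
$$
we have $s\in S$. Moreover $s=0$ implies $(z,w_1)\in A$. Write $y_0=(z_0,w_0)$, and let $N$ be a small closed ball centered at $(z_0,w_0,w_0)\in K$. Then $\Re h(z,w_1)<0$ on $K\cap\partial N\cap\{s=0\}$. By \eqref{2.1} and compactness, for large $\Lambda$ the function
$$
\psi=\Re\big(h(z,w_1)-\Lambda\sqrt s\,\big)
$$
is negative on $K\cap\partial N$. It vanishes at the center of $N$. But $\psi$ is the uniform limit on $K\cap N$ of the functions obtained by replacing $s$ with $s+\delta$, $\delta>0$, and these are pluriharmonic near $K\cap N$. This contradicts \eqref{2.2} for $K$.
\end{proof}

\section{Global complexification and regularity at the boundary}

We shall use two theorems in the following form.

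\begin{Pro}\label{p3.0}
\

\begin{enumerate}
\item[(i)] {\rm(Rothstein \cite{R55}; cf.\ \cite{F66}, \cite{ST71})} Let $B\subset\C^n$ be a ball, $U$ a neighborhood of $x\in\partial B$, and $W$ an analytic subset of $U\setminus\bar B$ of pure dimension $p\geq2$. Then in some neighborhood $U'$ of $x$ there is an analytic set $W'$, empty or of pure dimension $p$, with $W'\setminus\bar B=W\cap U'$.
\item[(ii)] {\rm(Artin \cite{A68})} If a finite system of convergent equations $h_j(\zeta,\eta)=0$ has a formal power series solution $\eta=\hat G(\zeta)$ without constant term, then it has a convergent solution without constant term.
\end{enumerate}
\end{Pro}

\begin{Thm}\label{t3.1}
There is a compact set $V\subset\C^n$ containing $M$ with the following properties.
\begin{enumerate}
\item[(i)] $V\setminus M$ is analytic in $\C^n\setminus M$, of pure dimension $p$ and finite volume. $M$ is orientable, and $d[V]=[M]$ for one of its orientations.
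\item[(ii)] There is a finite set $Z$ such that, near each point of $V\setminus Z$, $V$ is the union of finitely many $p$-dimensional complex manifolds and, if the point lies in $M$, of one sheet contained in none of them.
\item[(iii)] If $k=\infty$, then near every point of $M$, $V$ is the union of a sheet $Y$ and of an analytic set $W$, empty or of pure dimension $p$, which does not contain $Y$.
\end{enumerate}
\end{Thm}

\begin{Rem}
By the uniqueness statement of \cite{HL75}, $[V]$ is the Harvey--Lawson solution. Their existence theorem is not used in the proof. We call the sheet in (iii) the \emph{inner} sheet, and a sheet on the opposite side \emph{outer}.
\end{Rem}

\begin{proof}
We identify two sets which differ by a set of $2p$-dimensional Hausdorff measure zero, and we write $E+E'$ for the symmetric difference. A \emph{cycle} in an open set is a set identified there with an analytic subset which is empty or of pure dimension $p$. This analytic subset is unique, so being a cycle is a local property. Cycles form a group under $+$, and the sum of two opposite sheets is a cycle.

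We say that $V$ is a \emph{solution} in an open set if near each point $x$ of that set
\begin{equation}\label{3.1}
V=W+Y,
\end{equation}
where $W$ is a cycle, $Y$ is a sheet at $x$ if $x\in M$, and $Y=\emptyset$ if $x\notin M$. Sheets exist by Theorem~\ref{t2.2}, and it does not matter which one is used. If \eqref{3.1} holds near $x$, then $V$ is a solution in a neighborhood of $x$, because a sheet is a cycle away from $M$. The sum of two solutions is a cycle.

\smallskip
(a) \emph{Existence.} Place the origin outside $M$, and let $B_r$ be the ball of radius $r$ about it. The function $|\xi|^2$ has no local maximum on an analytic set of positive dimension. This has two consequences. First, there is at most one bounded solution in $\C^n\setminus\bar B_r$. Second, two germs of solutions at a point of $\partial B_r$ coincide if they agree outside $\bar B_r$.

For large $r$ the empty set is a solution in $\C^n\setminus\bar B_r$. Let $r_0$ be the infimum of the radii for which a bounded solution exists. By uniqueness there is a bounded solution $V$ in $\C^n\setminus\bar B_{r_0}$.

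Suppose $r_0>0$. Take $x\in\partial B_{r_0}$, and let $Y$ be a sheet at $x$ if $x\in M$, and empty otherwise. Near $x$, the set $V+Y$ is a cycle outside $\bar B_{r_0}$. By Proposition~\ref{p3.0}(i) it extends to a cycle $W'$ in a neighborhood of $x$. Then $W'+Y$ is a solution near $x$ which extends $V$. By the second consequence above, these local extensions have the same germ at each point of $\partial B_{r_0}$ at which two of them are defined. So they form, with $V$, a section of the sheaf of solutions over the closed set $\C^n\setminus B_{r_0}$. Such a section extends to a neighborhood, against the choice of $r_0$.

Hence $r_0=0$. By the Remmert--Stein theorem $V$ extends across the origin, and we have a bounded solution in $\C^n$. We represent it by the support of its $2p$-dimensional measure, and we represent cycles by analytic sets.

\smallskip
(b) \emph{Singular branches.} Let $Z$ be the set of $x\in\C^n$ at which the analytic set $W$ of \eqref{3.1} has a singular irreducible germ. Adding a smooth germ to a cycle inserts or deletes that germ and leaves the other irreducible germs unchanged. So $Z$ does not depend on the choice of the sheet. For the same reason, if \eqref{3.1} holds in a neighborhood $U$ of $x$, then $Z\cap U$ is the set of all points of $U$, on $M$ or off it, at which this one set $W$ has a singular irreducible germ.

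Let $\nu:\widetilde W\to W$ be the normalization. Its points correspond to the irreducible germs of $W$. The singular germs correspond to the analytic subset of $\widetilde W$ where $\widetilde W$ is singular or $\nu$ is not an immersion. Since $\nu$ is finite, $Z\cap U$ is analytic. Thus $Z$ is a bounded analytic subset of $\C^n$, and so it is finite.

\smallskip
(c) \emph{The branch at the boundary.} Let $x\in M$ and write \eqref{3.1} in a small neighborhood in which the interior of $Y$ is connected. Either $Y\cap W$ has measure zero, and then $V=Y\cup W$, or $Y\subset W$. Accordingly $[V]=[W]\pm[Y]$. Therefore $V$ has finite volume, and $d[V]$ is locally integration over $M$ with multiplicity one. This orients $M$ and proves (i).

Suppose $Y\subset W$. Then $Y$ lies in one irreducible germ $W_0$ of $W$ at $x$. If $W_0$ is smooth, the closure $Y'$ of $W_0\setminus Y$ is the opposite sheet, and $V$ is the union of $Y'$ and of the other germs of $W$. These do not contain $Y'$. For $x\notin Z$ all germs of $W$ are smooth, and (ii) follows.

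To prove (iii) it remains to show that $W_0$ is always smooth when $k=\infty$. In a chart, $Y$ is the graph of a map $G$, holomorphic on one side and $C^\infty$ up to $\Sigma$. Its Taylor series $\hat G$ at $0$ does not involve $\bar\zeta$. Let $h_1,\dots,h_m$ generate the ideal of $W_0$. Then $h_j(\zeta,G(\zeta))=0$, and so $h_j(\zeta,\hat G(\zeta))=0$ formally. By Proposition~\ref{p3.0}(ii), $W_0$ contains the graph of a holomorphic germ $(\C^p,0)\to(\C^{n-p},0)$. Being irreducible of dimension $p$, it equals that graph.
\end{proof}

For $k=\infty$, a \emph{filling} of $M$ is a compact Hausdorff space $\bar X=X\cup\partial X$ together with a map $F:\bar X\to\C^n$, subject to the following conditions. The space $X$ is a normal complex space of pure dimension $p$, and near $\partial X$ the space $\bar X$ is a $C^\infty$ manifold with boundary $\partial X$. The map $F$ has finite fibers, is holomorphic on $X$, is a $C^\infty$ immersion near $\partial X$, and sends $\partial X$ diffeomorphically onto $M$.

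\begin{Thm}\label{t3.3}
Let $k=\infty$. Then $M$ has a filling, which is unique up to isomorphism. Outside a finite subset of $X$, the space $X$ is smooth and $F$ is an immersion. Every $C^\infty$ CR function on $M$ extends holomorphically to $X$, smoothly up to the boundary. Moreover, $M$ is the $C^\infty$ boundary of a compact connected complex manifold with boundary.
\end{Thm}

\begin{proof}
Cover $\C^n$ by open sets $U$ in which $V=Y\cup W$, where $Y$ is the inner sheet or is empty. Over $U$ take the disjoint union $Y\sqcup\widetilde W$, with its natural map to $U$. Its points over $y\in U\setminus M$ correspond to the irreducible germs of $V$ at $y$. Its points over $y\in M$ correspond to the inner sheet and to the irreducible germs of $W$, and these are determined by $V$. By uniqueness of normalization the pieces glue to a space $\bar X$ with a proper map $F$ onto $V$. This is a filling, and $F$ is an immersion of a manifold outside the finite set $F^{-1}(Z)\cap X$.

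Every component of $\bar X$ meets $\partial X$, since a compact complex space of positive dimension has no finite map to $\C^n$. So $\bar X$ is connected. Hironaka's resolution of the finitely many singular points of $X$ yields the last assertion.

Let $(\bar X',F')$ be another filling and put $T=F'_*[X']$. Away from $M$, $T$ is a positive holomorphic chain. Near a point of $M$ it is the sum of such a chain and of a sheet. As $M$ is connected, this sheet is either everywhere outer or everywhere inner. In the first case $T+[V]$ would be a non-zero holomorphic chain in $\C^n$ with compact support, which is impossible. In the second case $T-[V]$ is a holomorphic chain with compact support, hence zero. Thus $F'^{-1}(U)$ consists of $Y$ and of a normal space which maps finitely, and generically one-to-one, onto $W$. This space is $\widetilde W$, which proves uniqueness.

Finally, the graph of a smooth CR function is a manifold of hypersurface type in $\C^{n+1}$. Let $(\bar X_1,(F_1,f_1))$ be its filling. The map $F_1$ is an immersion near $\partial X_1$. So its fibers in $X_1$ are compact analytic sets, on each of which $f_1$ takes finitely many values. These fibers are therefore finite, and $(\bar X_1,F_1)$ is a filling of $M$. By uniqueness it is $(\bar X,F)$, and $f_1$ is the required extension.
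\end{proof}

\begin{Exa}\label{e3.4}
Assertion (iii) of Theorem~\ref{t3.1} fails for every finite $k$. Let $m=2k+3$, and let $W=\{ab=c^m\}\subset\C^3$, a normal surface which is singular only at $0$. On the closed ball $\{|a-1|^2+|c|^2\leq1\}$ we have $|c|^2\leq2|a|$. So the derivatives of order at most $k$ of $b=c^m/a$ are $O(|a|^{1/2})$. The graph $Y\subset W$ of this function is thus a $C^k$ manifold with boundary, which meets the $b$-axis only at $0\in\partial Y$.

From the intersection of $W$ with a large closed ball remove the interior of $Y$ and a thin tube which joins $\partial Y$ to the sphere along the real segment $\{a\geq2,\ b=c=0\}$. After rounding the corners we get a compact set $V$, bounded by a connected $C^k$ manifold $M$ of hypersurface type with $0\in M$. By the uniqueness in step (a) of the proof, $V$ is the set of Theorem~\ref{t3.1}.

Now $V$ contains the small circles about $0$ in the $b$-axis. They are not contractible in $W\setminus\{0\}$, because they do not lift to loops under the covering $(s,t)\mapsto(s^m,t^m,st)$ by $\C^2\setminus\{0\}$. So at $0$ the set $V$ is not even a topological manifold with boundary, although it lies in a normal surface.
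\end{Exa}

\section{Pseudoconvexity and closed range of $\dib_b$}

In this section $k=\infty$. We identify $M$ with $\partial X$ and fix the sign of the Levi form by regarding $M$ as the boundary of $X$. As in \cite{B12}, $M$ is \emph{pseudoconvex-oriented} if its Levi form is positive semidefinite for one of its orientations.

\begin{Thm}\label{t4.1}
If $\dib_b$, acting on functions, has closed range in $L^2$ or in $C^\infty$, then the Levi form of $M$ is nowhere negative definite. When $\dim M=3$, $\dib_b$ has closed range in $L^2$ if and only if $M$ is pseudoconvex-oriented.
\end{Thm}

\begin{Rem}
The ``if'' part is Baracco's theorem \cite{B12}: on a smooth, compact, connected, pseudoconvex-oriented manifold of hypersurface type in $\C^n$, $\dib_b$ has closed range in $L^2$. In dimension $3$ the Levi form is a scalar, so the ``only if'' part follows from the first assertion.
\end{Rem}

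\begin{proof}
Suppose that the Levi form is negative definite on a compact neighborhood $N$ of $y\in M$. Let $f$ be an $L^2$ CR function, and write it as a jump $F^+-F^-$ in a chart at a point of $N$, with $D^+$ the inner side. Since $D^+$ is strongly pseudoconcave, $F^+$ extends across $\Sigma$ by Levi's theorem. By Lemma~\ref{l4.3} below, so does $F^-$. Thus $f$ is smooth near $N$. The closed graph theorem gives
\begin{equation}\label{4.1}
\sup_N|f|\leq C\|f\|
\end{equation}
for all such $f$, where $\|\cdot\|$ is the norm of $L^2(M)$.

In a chart at $y$, the Levi polynomial provides a holomorphic $P$ with $P(0)=0$ and $\Re P\leq-c|\zeta|^2$ on $\Sigma$ near $0$. Put $u_m=\chi e^{mP}$, where $\chi$ is a cut-off function with small support, equal to $1$ near $y$. The norm $\|u_m\|$ is bounded below by a negative power of $m$. On the other hand, every $C^l$ norm of $\dib_bu_m$ decays exponentially, and so does $u_m$ outside any neighborhood of $y$.

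If the range is closed in either topology, the open mapping theorem provides $L^2$ CR functions $f_m$ with $\|u_m-f_m\|=o(\|u_m\|)$. For a neighborhood $\omega\subset N$ of $y$, \eqref{4.1} yields
$$
(1-o(1))\|u_m\|\leq\|f_m\|_{L^2(\omega)}\leq C\operatorname{vol}(\omega)^{1/2}(1+o(1))\|u_m\|.
$$
This is false when $\omega$ is small.
\end{proof}

\begin{Lem}\label{l4.3}
Every CR distribution $f$ on $M$ extends to the inner sheet at every point.
\end{Lem}

\begin{proof}
Let $M^+$ be the open set where $f$ extends to the inner sheet. Let $M^-$ be the open set where there is an outer sheet to which $f$ extends. By Theorem~\ref{t2.2}, $M=M^+\cup M^-$. So there is a smooth real function $\tau$ on $M$ which is negative on $M\setminus M^+$ and positive on $M\setminus M^-$. Choose open sets $N^\pm\Subset M^\pm$ containing $\{\pm\tau\geq0\}$.

On the sheets we use coordinates $(x,t)$. Here $x\in M$ is the nearest point, and $t$ is the component along the inward unit normal to $T_xM$ in $T_xM+JT_xM$. For small $\delta$, the inner sheets form a collar $M\times[0,\delta)$ of $\bar X$. Together with the outer sheets over $N^-$, they make $N^-\times(-\delta,\delta)$ a complex manifold. By Proposition~\ref{p2.1}(ii), the extensions of $f$ define one holomorphic function $\tilde f$ on
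$$
\big(N^+\times(0,\delta)\big)\cup\big(N^-\times(-\delta,0)\big)\cup\big((N^+\cap N^-)\times(-\delta,\delta)\big).
$$

For small $\eps>0$ this set contains $M_\eps=\{t=\eps\tau(x)\}$, which is a smooth, compact, connected submanifold of $\C^n$ of hypersurface type. Replacing the collar of $\bar X$ by $\{\eps\tau(x)\leq t<\delta\}$ gives a filling $\bar X_\eps$ of $M_\eps$. By Theorem~\ref{t3.3}, including its uniqueness statement, $\tilde f|_{M_\eps}$ extends to a holomorphic function $f_1$ on $X_\eps$.

The functions $f_1$ and $\tilde f$ have the same trace on $M_\eps$, so they agree on $\{\eps\tau(x)\leq t<0\}$. Each point of $M$ with $\tau<0$ is interior to $X_\eps$, and near it $f$ is therefore the restriction of the holomorphic function $f_1$. Such a point belongs to $M^+$. Since $\tau<0$ on $M\setminus M^+$, we conclude that $M^+=M$.
\end{proof}

\end{document}
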